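\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Qbar}{\overline{\Q}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{main}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{remm}{Remark}

\begin{document}
\title[Sums of fourth powers of rational functions]%
{Sums of even powers and the fourth Pythagoras number of $\R(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

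\begin{abstract}
We show that a real rational function in one variable which is a sum of
fourth powers is a sum of four of them, and that three do not always
suffice. Thus the fourth Pythagoras number of $\R(t)$ is $4$.
More generally, for every even $d\ge4$ the $d$-th Pythagoras number of
$\R(t)$ lies between $4$ and $d$.
\end{abstract}

\maketitle

The $d$-th {\it Pythagoras number} $P_d(K)$ of a field $K$ is the least
$k$ such that every sum of $d$-th powers in $K$ is a sum of $k$ of them.
In \cite{B79} and \cite{B82}, Becker characterized the sums of $d$-th
powers by means of valuations, and proved that $P_d(K)$ is finite
whenever $P_2(K)$ is. This applies to the field $\R(t)$, for which
$P_2=2$. The first problem left by this theory is to find $P_4(\R(t))$.
Becker's upper bound was $36$, and in 1996 Choi, Lam, Prestel and
Reznick \cite{CLPR} obtained
\[ 3\le P_4(\R(t))\le 6. \]
As far as we know, these have remained the best bounds in print.

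In this paper we determine the exact value.

\begin{main}
For every even $d\ge4$ we have $4\le P_d(\R(t))\le d$. In particular,
\[ P_4(\R(t))=4. \]
\end{main}

We do not determine $P_d(\R(t))$ for $d\ge6$. We do show that if a very
general positive polynomial of large degree is written as a sum of fewer
than $d$ powers $g_i^d$, then the $g_i$ must satisfy a homogeneous
relation with rational coefficients (Corollary \ref{forced}).

The first section contains the upper bound. We deform a classical
identity for powers of $X^2+Y^2$, using a norm for which the estimates
do not depend on the degree. The linear part of the argument is a
quantitative form of the tangent space computation behind the theorem of
Fr\"oberg, Ottaviani and Shapiro \cite{FOS} that a general complex binary
form of degree $dn$ is a sum of $d$ powers of forms of degree $n$.
The equation to be solved defines a Fano hypersurface over $\R(t)$, so
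this half of the theorem is also related to Wu's recent work \cite{Wu} on
sections of rationally connected fibrations over real curves. Our proof
is elementary and does not use that work.

In the second section, we bound the number of parameters in a sum of
fewer than $d$ powers, independently of the degree of the denominator.
This combines a divisibility familiar from Waring's problem for
polynomials \cite{NS} with the usual dimension count for free rational
curves \cite[II.3]{Kollar}.

In the last section we treat the sums of three powers which escape this
count, and deduce the lower bound. Our examples have algebraically
independent coefficients, like those in Colliot-Th\'el\`ene's proof
\cite{CT} of the theorem of Cassels, Ellison and Pfister \cite{CEP} that
$P_2(\R(x,y))=4$.

\section{Powers of binary forms}

In this section we prove that $P_d(\R(t))\le d$. Here and in the rest of
the paper, $d$ is a positive even integer. We begin by reducing the
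question to one about binary forms.

\begin{lemma}\label{reduction}
Let $f\ne0$ be a sum of $d$-th powers in $\R(t)$. After multiplication by
a nonzero $d$-th power, $f$ becomes a polynomial which is strictly
positive on $\R$ and whose degree is divisible by $d$.
\end{lemma}

\begin{proof}
Write $f=\sum g_i^d$. At a point of $\P^1(\R)$, the leading coefficients
of the nonzero $g_i^d$ are positive, so they cannot cancel. Hence the
order of $f$ at every real point, including $\infty$, is divisible
by $d$. We may therefore clear the denominator of $f$, and then remove
its real zeros, using $d$-th powers. The result is positive, and its
order at $\infty$ is still divisible by $d$.
\end{proof}

Set $\zeta=e^{i\theta}$, and let $\cT_n$ be the space of real valued
functions of the form
\[
u(\theta)=\sum u_r\zeta^r,\qquad |r|\le n,\quad r\equiv n \pmod 2.
\]
Restriction to the circle $(X,Y)=(\cos\theta,\sin\theta)$ identifies the
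space of real binary forms of degree $n$ with $\cT_n$, compatibly with
products. We use the norm $\|u\|=\sum|u_r|$, which makes sense for any
absolutely convergent Fourier series. It satisfies
$\|uv\|\le\|u\|\,\|v\|$ and $\|\operatorname{Re}u\|\le\|u\|$.
For $w=(w_1,\dots,w_d)$ in $(\cT_n)^d$ we set $\|w\|=\sum\|w_j\|$.

\begin{example}\label{polygon}
The function $\cos^d\theta$ only involves the $\zeta^r$ with $r$ even and
$|r|\le d$. For such $r$, the sum $\sum_{j=1}^d e^{-irj\pi/d}$ vanishes
unless $r=0$. Hence there is a constant $\kappa>0$ such that the
functions $\ell_j(\theta)=\kappa\cos(\theta-j\pi/d)$ satisfy
\[ \ell_1^d+\dots+\ell_d^d=1. \]
For any $n\ge1$, the functions $c_j(\theta)=\ell_j(n\theta)$ belong to
$\cT_n$, have norm $\kappa$, and also satisfy $\sum c_j^d=1$.
\end{example}

The derivative of the map $(x_j)\mapsto\sum x_j^d$ at the point $(c_j)$ is
\[
L_n:(\cT_n)^d\to\cT_{dn},\qquad L_n(w)=d\sum c_j^{d-1}w_j.
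\]

\begin{lemma}\label{inverse}
There is a constant $A$, depending only on $d$, such that every $L_n$
has a linear right inverse $R_n$ of norm at most $A$.
\end{lemma}

\begin{proof}
The $d$ linear forms $\ell_j$ are pairwise non-proportional, so the
$\ell_j^{d-1}$ are a basis of the forms of degree $d-1$ (Vandermonde).
Thus for each odd $k$ with $|k|\le d-1$ there are complex numbers $b_{kj}$
such that $\zeta^k=d\sum_j b_{kj}\ell_j^{d-1}$. Replacing $\theta$ by
$n\theta$ gives
\[ \zeta^{kn}=d\sum\nolimits_j b_{kj}\,c_j^{d-1}. \]
Set $A=\max_k\sum_j|b_{kj}|$.

For these $k$, the intervals $[kn-n,kn+n]$ cover $[-dn,dn]$. So for each
even $s$ with $|s|\le dn$ we may choose a decomposition $s=kn+r$ with
$|r|\le n$. As $s$ is even and $k$ is odd, $r\equiv n\pmod2$.
Define a complex linear map $R$ by
\[ R(\zeta^s)=(b_{k1}\zeta^r,\dots,b_{kd}\zeta^r). \]
It has norm at most $A$, and $d\sum_j c_j^{d-1}R(u)_j=u$ for all $u$ in
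$\cT_{dn}$. Since $u$ and the $c_j$ are real valued, we may take
$R_n(u)=\operatorname{Re}R(u)$.
\end{proof}

The point of the next lemma is that $\eps$ does not depend on $n$.

\begin{lemma}\label{uniform}
There is an $\eps>0$, depending only on $d$, such that for all $n\ge1$
every $u\in\cT_{dn}$ with $\|u-1\|\le\eps$ has the form
$x_1^d+\dots+x_d^d$ with $x_j\in\cT_n$.
\end{lemma}

\begin{proof}
For $w\in(\cT_n)^d$ we have $\sum(c_j+w_j)^d=1+L_n(w)+Q(w)$, where
\[
Q(w)=\sum_{j=1}^d\sum_{p=2}^d\binom dp c_j^{d-p}w_j^p
\]
belongs to $\cT_{dn}$. Set $C=\sum_{p\ge2}p\binom dp\kappa^{d-p}$.
If $w$ and $w'$ have norm at most $\rho\le1$, then
$\|w_j^p-{w'_j}^p\|\le p\rho\,\|w_j-w'_j\|$ for $p\ge2$, and so
\[ \|Q(w)-Q(w')\|\le C\rho\,\|w-w'\|. \]
Take $\rho=\min\{1,1/(2AC)\}$ and $\eps=\rho/(2A)$, and consider the map
\[ T(w)=R_n\bigl(u-1-Q(w)\bigr). \]
On the closed ball of radius $\rho$ in $(\cT_n)^d$ we have
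$\|T(w)\|\le A\eps+AC\rho^2\le\rho$ and
$\|T(w)-T(w')\|\le\frac12\|w-w'\|$. Therefore $T$ has a fixed point $w$.
Applying $L_n$ to $w=T(w)$ yields $1+L_n(w)+Q(w)=u$, so we may take
$x_j=c_j+w_j$.
\end{proof}

\begin{theorem}\label{upper}
Let $f$ be a positive definite real binary form whose degree is divisible
by $d$. Then there are real binary forms $g\ne0$ and $x_1,\dots,x_d$
such that
\[ g^df=x_1^d+\dots+x_d^d. \]
Consequently, $P_d(\R(t))\le d$.
\end{theorem}

\begin{proof}
Let $dm$ be the degree of $f$. On the circle, $f^{-1/d}$ is a smooth
function of period $\pi$, so its Fourier series converges absolutely and
involves only even powers of $\zeta$. Its partial sums $g\in\cT_{2s}$
satisfy $\|g^df-1\|\to0$ as $s\to\infty$. Since $g^df$ belongs to
$\cT_{dn}$ for $n=m+2s$, Lemma \ref{uniform} applies when $s$ is large.
The last assertion follows from Lemma \ref{reduction}, by homogenizing.
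\end{proof}

\begin{remm}
The degree of $g$ depends on $f$, and not only on $\deg f$. This cannot be
avoided. Prestel showed in \cite{Prestel} that there is no bound on the
degrees needed to write the polynomials $t^4+Nt^2+1$ ($N=1,2,\dots$) as
sums of fourth powers in $\R(t)$.
\end{remm}

\section{Counting parameters}

We now turn to representations with fewer than $d$ terms. Throughout this
section and the next, $f\in\R[t]$ is a strictly positive polynomial of
degree $dm$ ($m\ge1$) with no multiple complex root. We write $\tau(f)$
for the transcendence degree over $\Q$ of the field generated by the
complex roots of $f$. For a very general $f$ we have $\tau(f)=dm$.

Suppose that $f$ is a sum of $k$ powers $g_i^d$, with $g_i\in\R(t)$.
Writing $g_i=x_i/z$ over a least common denominator, we obtain an identity
\begin{equation}\label{rep}
x_1^d+\dots+x_k^d=fz^d
\end{equation}
in $\R[t]$. The $x_i$ have no common complex root, since such a root is
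not a root of $z$ and would be a multiple root of $f$. Let $e$ be the
largest of their degrees. Leading terms do not cancel, so
$\deg z=e-m$. We set $x=(x_1,\dots,x_k)$. Multiplying $x$ and $z$ by the
same real constant, we may assume that some coefficient of some $x_i$
equals $1$.

\begin{defn}
We say that the representation \eqref{rep} is {\it special} if there is
a nonzero homogeneous polynomial $H$, with rational coefficients, such
that $H(x_1,\dots,x_k)=0$ in $\R[t]$.
\end{defn}

Every derivation $\partial$ of the field $\C$ acts on polynomials through
their coefficients, and extends to $\C(t)$ with $\partial t=0$.
We write $x'$ for the derivative of $x$ with respect to $t$.

\begin{lemma}\label{span}
If \eqref{rep} is not special, the vector space $\C(t)^k$ is spanned by
$x$, $x'$ and the $\partial x$, as $\partial$ runs through the
derivations of $\C$.
\end{lemma}

\begin{proof}
Suppose that a linear form $(\lambda_1,\dots,\lambda_k)$ on $\C(t)^k$
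vanishes on all of these vectors. The module of K\"ahler differentials
decomposes as
\[
\Omega_{\C(t)/\Q}=\C(t)\,\mathrm{d}t\ \oplus\
\bigl(\C(t)\otimes_{\C}\Omega_{\C/\Q}\bigr),
\]
and the linear forms on $\Omega_{\C/\Q}$ are the derivations of $\C$.
Hence $\sum\lambda_i\,\mathrm{d}x_i=0$ in this module. Together with
$\sum\lambda_ix_i=0$, this gives
\[ \sum\nolimits_{i<k}\lambda_i\,\mathrm{d}(x_i/x_k)=0. \]
By hypothesis the $x_i/x_k$ ($i<k$) are algebraically independent over
$\Q$, so their differentials are linearly independent. Thus
$\lambda_i=0$ for $i<k$, and then $\lambda_k=0$ as well.
\end{proof}

When $z$ is constant, $x$ has $k(m+1)$ coefficients. Our next result says
that allowing a denominator adds no parameters, as long as $k<d$ and the
representation is not special.

\begin{theorem}\label{count}
If $k<d$ and the representation \eqref{rep} is not special, then
\[ \tau(f)\le k(m+1)-1. \]
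\end{theorem}

\begin{proof}
We identify the sections of $\cO(e)^k$ on $\P^1_{\C}$ with the $k$-tuples
$w$ of polynomials of degree at most $e$. Let $Z$ be the finite subscheme
of the affine line defined by $z^{d-1}$. Since the $x_i$ have no common
root, the map
\[ \cO(e)^k\to\cO_Z,\qquad w\mapsto\sum x_i^{d-1}w_i \]
is onto. Its kernel $\cE$ is a vector bundle of rank $k$, and
\[ \deg\cE=ke-(d-1)(e-m)\le ke-k(e-m)=km. \]

By \eqref{rep}, $x$ is a section of $\cE$. If $\delta$ is either
differentiation with respect to $t$ or a derivation of $\C$, then
\[ d\sum x_i^{d-1}\,\delta x_i=\delta(fz^d) \]
is divisible by $z^{d-1}$. Hence $x'$ and all the $\partial x$ are also
sections of $\cE$. By Lemma \ref{span}, global sections generate $\cE$ at
the generic point. It follows that in the Grothendieck splitting
$\cE\cong\bigoplus\cO(a_i)$ every $a_i$ is non-negative. Therefore
\[ \dim H^0(\cE)=\deg\cE+k\le k(m+1). \]

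Now let $F$ be the field generated by the coefficients of the $x_i$, and
choose a transcendence basis $y_1,\dots,y_r$ of $F$ among these
coefficients. There are derivations $\partial_1,\dots,\partial_r$ of $\C$
with $\partial_iy_i=1$ and $\partial_iy_j=0$ for $i\ne j$. The sections
$x,\partial_1x,\dots,\partial_rx$ of $\cE$ are linearly independent over
$\C$, as one sees by looking first at the coefficient of $x$ which equals
$1$, and then at the $y_j$. Thus $r+1\le k(m+1)$. Finally, the roots of
$f$ are roots of $\sum x_i^d$, so they are algebraic over $F$ and
$\tau(f)\le r$.
\end{proof}

\begin{corollary}\label{forced}
If $m\ge d-1$ and the roots of $f$ are algebraically independent, every
representation of $f$ as a sum of fewer than $d$ powers $g_i^d$ is special.
\end{corollary}

\begin{proof}
For $k<d$ we have $k(m+1)-1\le(d-1)m+d-2<dm$.
\end{proof}

\section{Sums of three powers}

We now take $k=3$ and $d\ge4$. In this case a special representation is a
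map from the line onto a plane curve defined over $\Qbar$, and we can
count its parameters with the Riemann--Hurwitz formula.

Suppose then that \eqref{rep} is special. The morphism
$x:\P^1_{\C}\to\P^2_{\C}$ is not constant, because $e\ge m\ge1$. Its
image $\Gamma$ is a component of the curve $H=0$, so it is defined over
$\Qbar$. By L\"uroth's theorem, the normalization of $\Gamma$ has genus
zero. Hence $x$ factors as
\[
\P^1_{\C}\ \overset{\varphi}{\longrightarrow}\ \P^1_{\C}\
\overset{\nu}{\longrightarrow}\ \P^2_{\C},
\]
where the normalization map $\nu$ is defined over $\Qbar$. We write $n$
for the degree of $\varphi$.

Let $D=\sum\mu_\beta[\beta]$ be the pullback under $\nu$ of the Fermat
curve $X_1^d+X_2^d+X_3^d=0$. This is a divisor of degree
$d\cdot\deg\Gamma$, supported on $\P^1(\Qbar)$. The identity \eqref{rep}
becomes
\begin{equation}\label{divisors}
\varphi^*D=\operatorname{div}(f)+d\cdot\operatorname{div}(z),
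\end{equation}
where $\operatorname{div}$ is the divisor of zeros on the affine line.
Let $B$ be the set of points $\beta$ such that $d$ does not divide
$\mu_\beta$. For $\beta\in B$ we set $o_\beta=d/\gcd(d,\mu_\beta)$, so
that $o_\beta\ge2$.

If $P$ is a point of ramification index $e_P$ over $\beta$,
then \eqref{divisors} shows that $e_P\mu_\beta$ is congruent modulo $d$
to $1$ if $P$ is a root of $f$, and to $0$ otherwise. This has two
consequences:

\smallskip
\noindent (a) every root of $f$ lies over a point $\beta\in B$ with
$o_\beta=d$;

\noindent (b) if $P$ lies over $\beta\in B$ and is not a root of $f$,
then $o_\beta$ divides $e_P$.
\smallskip

The next lemma is where we use that the Fermat curve has no real points.

\begin{lemma}\label{four points}
The set $B$ has at least four elements.
\end{lemma}

\begin{proof}
Since $x$ has real coefficients, $\Gamma$ is stable under complex
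conjugation. Conjugation lifts to an involution $\sigma$ of the
normalization, which preserves $D$. A fixed point of $\sigma$ maps to a
real point of $\P^2$, so it is not in the support of $D$. Thus $B$ has an
even number of elements, and it is not empty by (a).

Suppose that $B=\{\beta,\sigma\beta\}$. These two points have the same
multiplicity $\mu$, which is prime to $d$ by (a). Since $d$ divides
$\deg D$, it divides $2\mu$. This is impossible, because $d\ge4$.
\end{proof}

\begin{lemma}\label{special}
If $k=3$, $d\ge4$ and the representation \eqref{rep} is special, then
$\tau(f)\le(d-1)m+1$.
\end{lemma}

\begin{proof}
For $\beta\in B$, let $a_\beta$ be the number of roots of $f$ over
$\beta$. By (b), the fiber $\varphi^{-1}(\beta)$ has at most
$a_\beta+(n-a_\beta)/o_\beta$ points. Therefore
\[
\sum_{\varphi(P)=\beta}(e_P-1)\ \ge\
\Bigl(1-\frac1{o_\beta}\Bigr)(n-a_\beta).
\]
We add these inequalities over $B$. By Lemma \ref{four points} we have
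$\sum(1-1/o_\beta)\ge2$, and by (a) we have
$\sum(1-1/o_\beta)\,a_\beta=(d-1)m$. So the fibers over $B$ contribute at
least $2n-(d-1)m$ to the ramification divisor of $\varphi$, whose degree
is $2n-2$. Hence $\varphi$ has at most $(d-1)m-2$ branch points
outside $B$.

Let $E\subset\C$ be the algebraic closure of the field generated by the
branch points of $\varphi$. As $B\subset\P^1(\Qbar)$, the transcendence
degree of $E$ is at most $(d-1)m-2$. A finite cover of $\P^1_{\C}$ whose
branch points lie in $\P^1(E)$ can be defined over $E$; see
\cite[\S4.6]{Sz}. The resulting model of the source has genus zero, so it
is $\P^1_E$. That is, there is a M\"obius transformation
$M\in PGL_2(\C)$ such that $\varphi\circ M$ is defined over $E$.
By (a), the roots of $f$ lie in $M(\P^1(E))$. Since $PGL_2$ has dimension
three, we get $\tau(f)\le(d-1)m+1$.
\end{proof}

\begin{theorem}\label{lower}
Let $d\ge4$ be even and $m\ge3$. Suppose that $f\in\R[t]$ is strictly
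positive of degree $dm$, and that its $dm$ complex roots are algebraically
independent over $\Q$. Then $f$ is a sum of $d$ elements of the form $g^d$
with $g\in\R(t)$, but it is not a sum of three such elements.
\end{theorem}

\begin{proof}
The first assertion is Theorem \ref{upper}. Suppose that $f$ had a
representation \eqref{rep} with $k=3$ (some of the $x_i$ may be zero).
If it is not special then $\tau(f)\le3m+2$ by Theorem \ref{count}, and
if it is special then $\tau(f)\le(d-1)m+1$ by Lemma \ref{special}.
Both bounds are less than $dm=\tau(f)$, a contradiction.
\end{proof}

Such polynomials exist for every $d$ and $m$: take a product of $dm/2$
factors $(t-a_j)^2+b_j^2$, where the real numbers $a_j$, $b_j$ are
algebraically independent. Theorems \ref{upper} and \ref{lower} therefore
prove the theorem stated in the introduction.

\begin{example}
Let $p_1,\dots,p_{12}$ be the first twelve primes, and set
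$s_j=\exp(\sqrt{p_j})$. By the Lindemann--Weierstrass theorem, the $s_j$
are algebraically independent. Hence
\[ f(t)=\prod_{j=1}^{6}\bigl((t-s_j)^2+s_{j+6}^2\bigr) \]
is a sum of four fourth powers in $\R(t)$, and is not a sum of three.
\end{example}

\begin{remm}
The hypothesis that $f$ has simple roots is essential in Lemma
\ref{four points}. Indeed, the identity
$\sum_{j=1}^3\cos^4(\theta-j\pi/3)=9/8$ expresses $(X^2+Y^2)^2$ as a sum
of three fourth powers. It corresponds to a real line which is bitangent
to the Fermat quartic at two conjugate points, so that $B$ has two
elements. Since every positive polynomial $h$ is a sum of two squares,
this identity shows that $h^2$ is always a sum of three fourth powers.
\end{remm}

\end{document}
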